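\documentclass[reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Op}{\operatorname{Op}_N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
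\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quantum variance for perturbed cat maps]{Quantum variance and Gaussian fluctuations for almost every perturbed cat map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Feingold--Peres and Eckhardt et al.\ on matrix element fluctuations for almost every map in an open family of kicked cat maps. These are nonlinear Anosov maps of the two-torus. The kick is a smooth function, drawn once from a Gaussian measure and kept fixed as the dimension $N$ tends to infinity. Almost surely, for every smooth observable and every choice of eigenbases, $N$ times the quantum variance converges to the predicted sum of classical correlations, and the scaled diagonal matrix elements have a Gaussian limiting distribution. The mean square of the off-diagonal elements is given by the classical power spectrum in windows of $N^\epsilon$ eigenvalues, and for time-reversal invariant observables these elements are Gaussian as well.
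\end{abstract}

\maketitle

\section{Introduction}

Let $U_N$ be $N\times N$ unitary matrices quantizing an ergodic map $B$ of the torus $\T^2$, and let $(\varphi_j)_{j=1}^N$ be orthonormal eigenbases. The quantum ergodic theorem \cite{BDB} says that for a smooth observable $a$ the quantum variance
\begin{equation}\label{eq:qv}
\frac1N\sum_{j=1}^N\Big|\langle\varphi_j|\Op(a)|\varphi_j\rangle-\int_{\T^2}a\Big|^2
\end{equation}
tends to zero. Feingold and Peres \cite{FP} and Eckhardt et al.\ \cite{EFK} predicted much more for a generic chaotic system. The variance should be asymptotic to $\cV(a)/N$, where $\cV(a)$ is a sum of classical correlations, and the fluctuations should be Gaussian. With its off-diagonal counterpart, this prediction is the one-particle form of the Eigenstate Thermalization Hypothesis (ETH) \cite{Deutsch,Srednicki}.

The prediction involves the evolution up to the Heisenberg time $N$, whereas semiclassical analysis reaches times of order $\log N$. Accordingly, the general upper bound on the quantum variance is only logarithmic \cite{Zelditch,Schubert}. Asymptotics are known for arithmetic systems \cite{KR,LS}, where they deviate from the generic prediction. Gaussian fluctuations are known for Wigner matrices \cite{CES,BL}, which have no classical dynamics. The closest result to ours is due to Shou \cite{Shou}, who obtained Gaussian fluctuations with a classical variance for Walsh-quantized baker's maps. Those propagators are periodic, and the Gaussian law comes from choosing Haar random bases in eigenspaces of dimension about $N/\log N$. Another line of work adds a random perturbation that depends on the semiclassical parameter \cite{CG,IV}. In that setting Moy \cite{Moy} recently obtained random matrix spectral fluctuations at scales corresponding to logarithmic times.

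In this paper we prove the prediction for typical members of a standard family of nonlinear Anosov maps \cite{BO}, with the usual Weyl quantization. The classical map does not depend on $N$, and there is no randomness in the choice of eigenbasis.

\subsection{Main results}
Write $e(x)=e^{2\pi ix}$. Fix an integer $b\ge1$. For a real function $f$ on $\T=\R/\Z$, put $v(q)=bq^2+f(q)$ and
\[
B(q,p)=(q',\,v'(q')-q),\qquad q'=p+v'(q).
\]
This map preserves area, and it is Anosov if $v''>1$. It is reversed by $\iota(q,p)=(q,-p)$. For $b=1$ and $f=0$ it is the cat map $\left(\begin{smallmatrix}2&1\\3&2\end{smallmatrix}\right)$. Its quantization acts on functions on the lattice $N^{-1}\Z/\Z$ with kernel
\begin{equation}\label{eq:U}
U_N(q',q)=N^{-1/2}e\big(N[v(q')-qq'+v(q)]\big).
\end{equation}
For $\xi=(k,j)\in\Z^2$, the character $e_\xi=e(kq+jp)$ is quantized by $(\hat e_\xi\psi)(q)=e(k(q+\frac j{2N}))\psi(q+\frac jN)$, and $\Op(a)=\sum_\xi\hat a(\xi)\hat e_\xi$. For real $a$, set $a_0=a-\int a$ and
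\[
\cC_a(t)=\int a_0\,(a_0\circ B^t),\qquad \cS_a(\omega)=\sum_{t\in\Z}e^{it\omega}\cC_a(t),\qquad
\cV(a)=\sum_{t\in\Z}\Big(\cC_a(t)+\int a_0\,(a_0\circ B^t\circ\iota)\Big).
\]
If $a\circ\iota=a$, then $\cV(a)=2\cS_a(0)$. This is the factor $2$ predicted in \cite{EFK} under time-reversal symmetry.

Let $s_0=10^5$. Given a real $f_0\in C^{s_0}(\T)$ and numbers $\sigma_k>0$, we take
\begin{equation}\label{eq:f}
f(q)=f_0(q)+\sum_{k\ge1}\sigma_k\big(Z_k\cos2\pi kq+Z_k'\sin2\pi kq\big),
\end{equation}
where $Z_k,Z_k'$ are independent standard Gaussians. For an orthonormal eigenbasis $U_N\varphi_j=e^{i\lambda_j}\varphi_j$, define
\[
a_{jl}=\sqrt N\,\langle\varphi_j|\Op(a_0)|\varphi_l\rangle .
\]

\begin{thm}\label{thm:main}
There is a nondecreasing function $s_*(k)\to\infty$ with the following property. Suppose that $k^{-s_*(k)}\le\sigma_k\le k^{-s_0-2}$ for all large $k$, and let $f_0$ be arbitrary. Then almost surely on the event $\{\min v''>5/4\}$, the following holds for every real $a\in C^\infty(\T^2)$ and every choice of eigenbases, as $N\to\infty$ through all integers.
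\begin{enumerate}[(i)]
\item The scaled quantum variance converges: $\frac1N\sum_ja_{jj}^2\to\cV(a)$.
\item The measure $\frac1N\sum_j\delta_{a_{jj}}$ converges weakly, and with all its moments, to $\mathcal N(0,\cV(a))$.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}[leftmargin=*]
\item The $\sigma_k$ may decay faster than every power, in which case the random series lies in $C^\infty(\T)$. Since $f_0$ is arbitrary, the conclusion is prevalent in the sense of \cite{HSY}, and in particular dense, among smooth kicks with $v''>5/4$. These kicks form a $C^2$ neighborhood of $f=0$.
\item The theorem does not exhibit an explicit $f$, and it does not cover measures on analytic kicks. The constants $5/4$ and $s_0$ are chosen for convenience.
\end{enumerate}
\end{rmk}

The second result is the off-diagonal part of ETH. Let $P_y(\lambda)=\sum_{t\in\Z}e^{-y|t|+it\lambda}$ be the Poisson kernel.

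\begin{thm}\label{thm:eth}
In the setting of Theorem~\ref{thm:main}, the following also holds almost surely, for all such $a$ and all eigenbases.
\begin{enumerate}[(i)]
\item For every $\epsilon\in(0,1)$ and $y=N^{\epsilon-1}$, uniformly in $E,E'\in\R$,
\[
\frac1{N^2}\sum_{j,l}P_y(\lambda_j-E)P_y(\lambda_l-E')|a_{jl}|^2\to\cS_a(E-E').
\]
\item If $a\circ\iota=a$, then $N^{-2}\sum_{j,l}\delta_{(\lambda_j-\lambda_l,\,|a_{jl}|^2)}$ converges weakly to the law of $(\omega,\cS_a(\omega)Z^2)$. Here $\omega$ is uniform on $\R/2\pi\Z$ and $Z$ is an independent standard real Gaussian.
\end{enumerate}
\end{thm}

\subsection{Outline and notation}
\begin{itemize}[leftmargin=*]
\item Section~\ref{sec:prelim} reduces the theorems to a statement about a mesoscopic noise, sets up some tensor inequalities, and outlines the proof.
\item Section~\ref{sec:meas} studies the evolution interrupted by position measurements.
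\item Section~\ref{sec:phase} uses the noise to obtain cancellation up to times $N^\kappa$.
\item Section~\ref{sec:flow} propagates these estimates to just above the level spacing.
\item Section~\ref{sec:gauss} proves the Gaussian laws.
\end{itemize}

We write $\tr=N^{-1}\Tr$, $\|\cdot\|$ for operator norms, and $|\cdot|$ for Euclidean (Hilbert--Schmidt) norms. Linear maps on matrices are normed as operators for $|\cdot|$, and $Y\otimes Y'$ is identified with $Z\mapsto YZY'^{\mathsf T}$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. We write $X\prec\phi$, or $X=O_\prec(\phi)$, if $\mathbb P(|X|>N^\epsilon\phi)$ is negligible for every $\epsilon>0$. Resolvent expressions below are polynomially Lipschitz in the matrix and in the spectral parameters. By a net argument, bounds on them hold simultaneously in all spectral parameters and flow times. A bound $X\prec1+N^{-c}\phi$ that follows from $X\prec\phi$ for every $\phi\ge1$ gives $X\prec1$ by iteration.

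\section{Background and preliminaries}\label{sec:prelim}

\subsection{Classical and quantum maps}
Call $f$ \emph{$K$-admissible} if it is a trigonometric polynomial of degree at most $N^{1/5000}$ with $\|f\|_{C^8}\le K$ and $v''\ge5/4+1/K$. The positions along an orbit of $B$ satisfy
\begin{equation}\label{eq:orbit}
q_{t+1}+q_{t-1}=2v'(q_t)\pmod 1.
\end{equation}
Area-preserving Anosov maps of $\T^2$ are mixing, and their transfer operators have a spectral gap that is stable under smooth perturbation \cite{GL}. By compactness there are $C,c>0$, depending on $K$, such that
\begin{equation}\label{eq:mix}
\Big|\int a\,(a'\circ B^t)-\int a\int a'\Big|\le Ce^{-c|t|}\|a\|_{C^2}\|a'\|_{C^2}.
\end{equation}
The matrices $\hat e_\xi$, with $\xi$ taken modulo $N$, are orthonormal for $\tr(Y^*Z)$, and $\Op(a)^{\mathsf T}=\Op(a\circ\iota)$. The matrix $U_N$ is symmetric. Hence it has a real orthonormal eigenbasis, and all functions of it are symmetric.

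\subsection{Reduction to a mesoscopic noise}\label{sub:noise}
Fix $\delta\in(0,10^{-4}]$, and put $M=\lfloor N^\delta\rfloor$ and $r=N^{1/1000}$. Fix a nonzero $h\in C_c^\infty(-1,1)$ with $h\ge0$. For lattice points $x$ let $H_x(q)=c_Nh(M(q-x))$, normalized so that $\sum_xH_x^2=1$ on the lattice. We identify functions of $q$ with diagonal matrices.

The channel $\cD(Z)=\sum_xH_xZH_x$ describes a position measurement with resolution $1/M$. It multiplies the $(q,q')$ entry by
\begin{equation}\label{eq:cov}
\sum_xH_x(q)H_x(q')=\sum_{k\bmod N}p_k\,e(kq)e(-kq').
\end{equation}
This function is nonnegative and vanishes for $|q-q'|>2/M$. The $p_k$ are probabilities, $\max p_k=p_0\asymp1/M$, and their mass on $|k|>M^2$ is negligible. Define
\[
V_x=\frac{H_x-\tr H_x}{\sqrt{1-p_0}},\qquad \Phi(Z)=\sum_xV_xZV_x=\frac{\cD(Z)-p_0Z}{1-p_0},\qquad\Omega(Z)=(\tr Z)I,
\]
and $\cD^\circ=\cD-\Omega$, $\Phi^\circ=\Phi-\Omega$. Note that $\sum_xV_x^2=1$ and $\cD^\circ\ge0$.

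Divide the lattice into $M$ nearly equal arcs $I_i$, called cells. The functions $\chi_i=(Np_0)^{-1/2}\sum_{x\in I_i}H_x$ sum to $1$ on the lattice. Let $\tilde\chi_i\ge0$ be smooth bumps at scale $1/M$ that equal $1$ on the support of $\chi_i$. For an admissible $f$, our random model is
\begin{equation}\label{eq:model}
U=e^{iW/2}U_Ne^{iW/2},\qquad W=\sum_i\zeta_i\tilde\chi_i+\sum_xg_xH_x .
\end{equation}
The $\zeta_i$ and $g_x$ are independent centered Gaussians. The $\zeta_i$ have variance $M^2$, and the $g_x$ have a common variance $M^2+O(1)$. Thus $U$ is the matrix \eqref{eq:U} for the kick $f+W/4\pi N$, and $\|W\|_{C^k}\prec M^{k+1}$.

\begin{prop}\label{prop:main}
Fix $K$ and $\delta$. The following estimates hold uniformly for $K$-admissible $f$ and real $a$ with $\|a\|_{C^4}\le K$. They hold simultaneously for all eigenbases of all unitaries within distance $N^{-10}$ of $U$. Each has an error $O_\prec(N^{-c})$, with $c>0$ depending on the fixed parameters.
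\begin{enumerate}[(i)]
\item For each $p\in\mathbb N$, $\frac1N\sum_ja_{jj}^p\approx\cV(a)^{p/2}\,\E Z^p$.
\item For each $\epsilon$, the two sides in Theorem~\ref{thm:eth}(i) agree.
\item If $a\circ\iota=a$, then for each $p$ and each smooth $\vartheta$ on the circle,
\[
N^{-2}\sum_{j,l}\vartheta(\lambda_j-\lambda_l)|a_{jl}|^{2p}\approx\E Z^{2p}\int_0^{2\pi}\vartheta\,\cS_a^p\,\frac{d\omega}{2\pi}.
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:eth}]
List the countably many statements of the proposition with $\epsilon$ rational and $\vartheta$ a character. Other $\epsilon$ follow by the semigroup property of $P_y$. Let $W^\flat$ be the part of the Fourier series of $W$ with $1\le|k|\le M^2$.

For $i\ge1$ take $K=i$ and $\delta=10^{-4}/i$. Choose increasing $N_i$ so that for $N\ge N_i$, and each $f,a$ as in the proposition, the following holds with probability at least $1-N^{-5}$: the first $i$ statements have error at most $1/i$, $\|W^\flat\|_{C^8}\le N^{1/2}$, and $W-W^\flat$ is within $N^{-11}$ of a constant. Let $s_*(N)$ be the largest $i$ with $N_i\le N$, and use this $i$ in dimension $N$.

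Let $f^\flat$ be the truncation of \eqref{eq:f} at frequency $N^{1/5000}$. Almost surely $f\in C^{s_0}$, so truncation changes $U_N$ by $O(N^{-18})$. For $k\le M^2$ we have $\sigma_k\ge cM^{-2i}\ge cN^{-1/5000}$, while $\E\|W^\flat\|_{L^2}^2=O(M^2)$. The covariance of $f^\flat$ therefore dominates that of $W^\flat/4\pi N$, and on a larger probability space
\[
f^\flat=f_N+W^\flat/4\pi N
\]
with $f_N$ independent of $W$. Almost surely $f_N\to f$ in $C^8$. On $\{\min v''>5/4\}$, $f_N$ is thus eventually admissible, and its classical quantities converge to those of $f$ by \eqref{eq:mix}. A constant in $W$ only rotates the spectrum. Conditioning on $f_N$ and using the Borel--Cantelli lemma gives the conclusions for a countable dense set of observables.

A union bound gives the same estimates for the real and imaginary parts of all $(1+|\xi|)^{-4}e_\xi$ with $|\xi|\le N$, and for their $\iota$-even parts. The even moments above and the sums in Theorem~\ref{thm:eth}(i) are powers of seminorms in $a$. Using the trivial bound for $|\xi|>N$, each of these seminorms is eventually at most $C\sum_\xi|\hat a(\xi)|(1+|\xi|)^4$. The conclusions therefore extend to all smooth $a$. Weak convergence follows from convergence of moments.
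\end{proof}

From now on $K,\delta$ are fixed, and $A=\Op(a_0)-\tr\Op(a_0)$. The subtracted constant is $O(1/N)$ and plays no role.

\subsection{Words}\label{sub:words}
A \emph{letter} is a finite family $X=(X_x)$ of matrices. Its \emph{size} is $\max(\|\sum X_xX_x^*\|,\|\sum X_x^*X_x\|)^{1/2}$, and the size of a plain matrix is its norm. A \emph{word} is a product of letters and matrices in which each index occurs once or twice. An index occurring once is a \emph{leg}. An index occurring twice is summed, and is a \emph{chord}. We write $|Y|$ for the Euclidean norm over matrix entries and legs.

An \emph{orientation} labels each leg ``in'' or ``out''. An oriented word is then an operator
\[
Y:\C^N\otimes\ell^2(\text{in-indices})\to\C^N\otimes\ell^2(\text{out-indices}),
\]
with norm $\|Y\|$. Taking the adjoint reverses the orientation. We always label the left end of a chord ``in'' and its right end ``out''. A chord cut by passing to a subword becomes a leg with that label.

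Let $\Gamma(Y)$ be the norm of $Y$ as a map from $\ell^2(\text{in-indices})$ to $\C^{N\times N}\otimes\ell^2(\text{out-indices})$. Thus $\Gamma(Y)\le|Y|$. Let $\Gamma_0(S)=\sup_{|u|=1}|\sum_xu_xS_x|$ be the value of $\Gamma$ when all legs are ``in''. Its square is the norm of the Choi matrix $\sum_x|S_x\rangle\langle S_x|$ of the channel $Z\mapsto\sum_xS_xZS_x^*$. For example, $\Gamma_0(H)^2=Np_0\asymp N/M$. The letters $\chi$ and $V$ are images of $H$ under bounded maps of the index space. Replacing a leg $H$ by one of them increases these norms by at most a constant factor.

\begin{lem}\label{lem:words}
\begin{enumerate}[(i)]
\item If $Y=Y_2Y_1$, then $\|Y\|\le\|Y_2\|\|Y_1\|$.
\item Let $Y'$ be a subword of $Y$ that cuts no chord, and let $L$ be the product of the sizes of the other factors. Then $\Gamma(Y)\le L\,\Gamma(Y')$ and $|Y|\le L|Y'|$.
\item Suppose $S,Y_1,Y_2$ share no index. Then $|Y_2SY_1|\le\Gamma_0(S)|Y_2||Y_1|$ and $|\Tr(SY_1)|\le\Gamma_0(S)|Y_1|$. If all legs of $S$ are ``out'', then $\|Y_2S\|\le\Gamma_0(S)\Gamma(Y_2)$.
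\end{enumerate}
\end{lem}

\begin{proof}
For (i), $Y$ is the composition of $Y_1$ and $Y_2$, each tensored with an identity. For (ii), start from $Y'$ and multiply by the other factors one at a time, on the left or right. Each step creates or contracts an index, or neither, and its norm is at most the size of the factor. For (iii), write $S_x=\sum_{ij}K_{x,ij}E_{ij}$ in matrix units. The matrix $(K_{x,ij})$ has norm $\Gamma_0(S)$, so it suffices to treat $S=(E_{ij})$. In that case all three statements are equalities.
\end{proof}

We use the matrix Khintchine inequality \cite{Tropp}. For independent signs or standard Gaussians $\epsilon_x$ and matrices $Y_x$ of dimension $D$,
\begin{equation}\label{eq:khin}
\Big(\E\Big\|\sum\epsilon_xY_x\Big\|^p\Big)^{1/p}\le C\sqrt{p+\log D}\,\max\Big(\Big\|\sum Y_xY_x^*\Big\|,\Big\|\sum Y_x^*Y_x\Big\|\Big)^{1/2}.
\end{equation}
The maximum is over the two orientations of the leg $x$. There is also a version for independent Brownian motions $\beta_x$. If $D\le N^C$ and both orientations of $Y_x(s)$ have norm $\prec\phi(s)$, then
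\begin{equation}\label{eq:mart}
\Big\|\int\sum_xY_x\,d\beta_x\Big\|\prec\Big(\int\phi^2ds\Big)^{1/2}.
\end{equation}
To see this, stop when the bound fails by a factor $N^\epsilon$, and apply It\^o's formula to $\Tr\cosh$ of a multiple of the Hermitian dilation.

\subsection{Proof outline}
The noise is invisible classically, but it randomizes quantum phases. It has only about $M$ effective parameters, far fewer than a random matrix has.

For times up to $N^\kappa$ we justify a form of Berry's diagonal approximation \cite{Berry} in operator norm. A decoupling inequality allows us to insert position measurements into the evolution, and the measured evolution forgets its initial state after $C\log N$ steps. Mesoscopic noise of this kind appears in \cite{IV,Moy}, and relaxation of noisy quantum maps was studied in \cite{FNW}.

We then add the last part of the noise as a Brownian motion and follow resolvents along characteristics, a standard device in random matrix theory (see e.g.\ \cite{CEH}). It\^o's formula produces longer and longer words. The hierarchy closes because a long word either is very small or contains a run of legs that again erases the state. The control of crossing index patterns is in the spirit of \cite{HP,BBvH}. The outcome is that the variance of $A$ in a spectral window keeps its classical value down to the level spacing. At that scale, the $V_x$ together have the covariance of a GOE matrix.

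Consequently, there is a direction in parameter space that essentially just rotates two nearby eigenvectors into each other. Integration by parts along it gives Stein's identity for the Gaussian. Such rotations also drive the eigenvector flow of \cite{BY}. See \cite{BH} for a Stein-type approach to eigenvalues.

\section{Time evolution with position measurements}\label{sec:meas}

This section uses only the derivative bounds on $W$, and its statements hold outside an event of negligible probability. Call a triple $(x_1,x_2,x_3)$ \emph{classical} if $x_1+x_3=2v'(x_2)+O(1/M)$ modulo $1$, with a large fixed constant. Any two entries of a classical triple confine the third to $O(1)$ cells. We have
\begin{equation}\label{eq:triple}
H_{x_3}UH_{x_2}UH_{x_1}\ \text{is negligible unless $(x_1,x_2,x_3)$ is classical.}
\end{equation}
Indeed, the sum over the middle position $q$ has phase $N[2v(q)-q(q_1+q_3)]$ and an amplitude varying at scale at least $1/r$. Poisson summation and non-stationary phase apply. The same holds with $\chi$ in place of $H$, or with boundedly many extra factors $H_x$ or $e(kq)$, $|k|\le r$.

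Let $m=\lfloor c_1\log M\rfloor$, with $c_1$ so small that $C^m\le M^{1/10}$ for the one-step growth constants $C$ below. A set of times is \emph{dense} in an interval if every time of the interval is within $m$ steps of two consecutive times of the set in that interval. Let $\cU(Z)=UZU^*$. A \emph{measured evolution} of length $t\le M$ is a product of $t$ factors $\cU$, with factors $\cD$ inserted at a dense set of times. We also allow $O(M)$ further factors $\cD$, and boundedly many conjugations by $\hat e_\xi$ with $|\xi|\le r$.

\begin{lem}\label{lem:meas}
There is an integer $T\asymp\log N$ such that every measured evolution $\Psi$ of length $t$ satisfies the following.
\begin{enumerate}[(i)]
\item If $t\ge T$, then $\|\Psi-\Omega\|\le N^{-10}$. In particular, if $\Psi$ is the channel of a word $S$, then $\Gamma_0(S)^2\le2/N$.
\item If $t\ge1$, the trace of $\Psi$ as an operator on matrices is $O(r^2)$. Here conjugations by arbitrary $\hat e_\xi$ are allowed.
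\item $\tr(A\Psi(A))=\cC_a(t)+O(1/r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the basis $\hat e_\xi$, with $\xi=(k,j)$ and $|k|,|j|\le N/2$. The channel $\cD$ and the conjugations by $\hat e_{\xi'}$ are diagonal, and $\cD$ vanishes for $|j|>2N/M$. Conjugation by the Fourier transform rotates $\xi$ by a right angle. Conjugation by $e(N\tilde v)$, where $\tilde v=v+W/4\pi N$, keeps $j$ and multiplies the entry with midpoint $q$ by
\begin{equation}\label{eq:kick}
e\big(-N[\tilde v(q+j/2N)-\tilde v(q-j/2N)]\big).
\end{equation}
The derivative of this phase is $-j$ times an average of $\tilde v''$, and its $p$th derivative is $O(|j|r^{(p+1)/5})$. By Poisson summation and non-stationary phase, after discarding negligible entries, $k$ changes by $-\rho j+O(r)$ with $9/8\le\rho\le C$. Every remaining path of frequencies satisfies
\[
j_{s+1}+j_{s-1}=\rho_sj_s+O(r)\pmod N,\qquad 9/4\le\rho_s\le C.
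\]
Density gives $|j_s|\le CNM^{-9/10}$ at all times, so the congruence is an equality. The discrete maximum principle yields
\begin{equation}\label{eq:max}
|j_s|\le Cr+|j_0|e^{-cs}+|j_t|e^{-c(t-s)}.
\end{equation}
The other coordinate $k$ is controlled by two consecutive $j$'s. On a closed path the maximum principle gives $|\xi|\le Cr$ throughout. Since $\|\Psi\|\le1$, this proves (ii).

By \eqref{eq:max}, a path whose end frequencies are $O(r)$ stays at frequency $O(r)$. There, \eqref{eq:kick} is $e(-jv'(q))+O(N^{-3/4})$, and the diagonal factors are $1+O(N^{-3/4})$. The classical operator $a\mapsto a\circ B^{-1}$ satisfies the same constraints on paths. Compress each step of both evolutions to frequencies $O(r)$ and telescope. This gives
\begin{equation}\label{eq:egorov}
\tr\big(\hat e_{\xi'}^*\Psi(\hat e_\xi)\big)=\int\overline{e_{\xi'}}\,(e_\xi\circ B^{-t})+O(N^{-1/2}),\qquad|\xi|,|\xi'|\le Cr.
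\end{equation}
Statement (iii) follows, since $\sum_{|\xi|>r}|\hat a(\xi)|=O(1/r)$.

For (i), consider three consecutive pieces of length $C\log N$. By \eqref{eq:max}, the frequencies at both ends of the middle piece are $O(r)$. By \eqref{eq:egorov} and \eqref{eq:mix}, the product of the three pieces is $\Omega+O(N^{-1/3})$. All factors preserve $I$ and the trace, so forty such products give (i).
\end{proof}

Let $Y$ be a word of length $O(M)$ in $U$, legs $H$, and boundedly many factors $e(kq)$ with $|k|\le r$. Then $\mathbf P(x)=|Y_x|^2/N$ is a probability distribution on the leg indices. Indices of legs placed at the same time $s$ agree up to $2/M$, and we write $x_s$ for one of them.

\begin{lem}\label{lem:anti}
Let $\sum_s\epsilon_sx_s$ be a nonzero integer combination whose positive coefficients sum to at most $2$, and whose negative coefficients sum to at least $-2$. Suppose the legs are dense within distance $2T$ of each time involved. Then $\sum_s\epsilon_sx_s$ lies in a given arc of length $O(1/M)$ with $\mathbf P$-probability $O(M^{-1}\log M)$.
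\end{lem}

\begin{proof}
By Fej\'er's majorant, it suffices to bound the $k$th Fourier coefficient of the law by $C/|k|$ for $1\le|k|\le M$. This coefficient is $\tr\Psi'(I)$, where $\Psi'$ is the channel of $Y$ with $\cD$ at time $s$ replaced by $Z\mapsto\sum_xe(k\epsilon_sx)H_xZH_x$. The latter map multiplies entries by $e(k\epsilon_sq)c(q-q')$, where $|c|\le1$, $c$ is $O(M)$-Lipschitz, and $c$ vanishes outside $[-2/M,2/M]$.

By Lemma~\ref{lem:meas}(i), the coefficient factorizes across any gap longer than $2T$ between the times involved. We may therefore assume there is no such gap. The proof of \eqref{eq:egorov} then bounds the coefficient by $|\int_{\T^2}e(k\sum\epsilon_sq_s)|+O(N^{-1/2})$.

Call the first time involved $1$, and use $(q_0,q_1)$ as coordinates. Put $u_s=\partial q_s/\partial q_1$ and $\rho_s=u_{s+1}/u_s$. By \eqref{eq:orbit}, $\rho_s=2v''(q_s)-1/\rho_{s-1}\ge2+c$. This is where $v''>5/4$ is needed. Induction gives $|\partial_{q_1}\rho_s|\le Cu_s$, hence $|\partial_{q_1}u_s|\le Cu_s^2$. If $t$ is the last time involved, the first derivative of $\sum\epsilon_sq_s$ has modulus at least $cu_t$, and the second is at most $Cu_t^2$. One integration by parts in $q_1$ finishes the proof.
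\end{proof}

\section{Phase cancellation up to polynomial times}\label{sec:phase}

Let $n=N^\kappa$. Call a quantity \emph{small} if it is $O_\prec(n^CM^{-1/4})$, with $C$ depending only on $K,\delta$ and $b$. Finitely many such $C$ occur. We fix $\kappa>0$ so that $n^{C+10}\le M^{1/8}$ for all of them.

\subsection{Decoupling}
A function of the independent variables $\zeta_i$ has \emph{degree at most $D$} if it is a sum of functions, each depending on at most $D$ of them. Write $\E_S$ for the average over the variables with index in $S$.

\begin{lem}\label{lem:dec}
Let $Y_i$ take values in a normed space, have degree at most $D$, and satisfy $\E_iY_i=0$. For independent signs $\epsilon_i$ and $p\ge1$,
\[
\Big\|\sum Y_i\Big\|_{L^p}\le8D^4\Big\|\sum\epsilon_iY_i\Big\|_{L^p}.
\]
\end{lem}

\begin{proof}
We use Markov's inequality twice: a vector-valued polynomial of degree $D$ on $[0,1]$ has derivative at most $2D^2$ times its supremum.

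Fix $S$, and average over resampling each variable in $S$ with probability $1-\rho$. This operator is a contraction on $L^p$, and on our functions it is a polynomial of degree at most $D$ in $\rho$. Its derivative at $\rho=0$ sends $Y_i$ to $\E_{S\setminus i}Y_i$ for $i\in S$. Given the variables outside $S$, these images are independent and centered. Symmetrization therefore gives
\[
\Big\|\sum_{i\in S}\E_{S\setminus i}Y_i\Big\|_{L^p}\le4D^2\Big\|\sum\epsilon_iY_i\Big\|_{L^p}.
\]
Now average the sum on the left over a random $S$ that contains each index independently with probability $\rho'$. The result is a polynomial of degree at most $D$ in $\rho'$, and its derivative at $0$ is $\sum Y_i$.
\end{proof}

Consider an expression $Y$ that is polynomial of degree $O(n)$ in the entries of $U$, with no conjugate entries. Expanding it in paths shows that it has degree $O(n)$ in $\zeta$. Insert $1=\sum\chi_i$ next to a chosen factor $U$, so that $Y=\sum Y_i$. Every path in $Y_i$ depends on $\zeta_i$ through $e^{i\omega\zeta_i}$ with $\omega\ge1/2$. In all our applications the path amplitudes sum in absolute value to $N^{O(n)}$, so $\E_iY_i=O(N^{O(n)}e^{-M^2/8})$ is negligible.

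Applying Lemma~\ref{lem:dec} at a bounded number $L$ of places, we may insert independent factors $\sum_i\epsilon_i\chi_i$ there, at the cost of $O(n^{4L})$ in $L^p$. Khintchine's inequality then turns these factors into legs. Up to negligible errors, we obtain two rules.
\begin{itemize}[leftmargin=*]
\item To bound $|Y|$, we may insert $L$ legs $H$ at a cost $n^{O(L)}$.
\item To bound $\|Y\|$, we may insert $L$ legs $\chi$ at a cost $n^{O(L)}$, taking the maximum over their orientations.
\end{itemize}
For the first rule, the cost is a power of $\log N$ if the degree is $O(\log N)$. Note that boundedly many legs suffice to be dense in an interval of length $O(\log N)$.

A \emph{monomial} is a word of length $O(n)$ in $U$ and $H$, with boundedly many letters at each time.

\begin{lem}\label{lem:L2}
We have $|Y|\prec n^C\sqrt{N/M}$ in each of the following cases.
\begin{enumerate}[(i)]
\item $Y$ is a monomial with exactly one chord, and its ends are at different times.
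\item $Y$ is a monomial without chords, restricted to indices for which three given legs, at times $s_1,s_2,s_3$, form a classical triple, and $\{s_1,s_3\}\ne\{s_2-1,s_2+1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $Y$ by powers of $U$ at both ends, which preserves $|Y|$. Insert legs at and next to the times in question, and densely around them. In case (i), with ends at $s,s'$, the word vanishes unless $x_s-x_{s'}=O(1/M)$. Restrict to such indices, expand the chord by \eqref{eq:cov}, and apply Lemma~\ref{lem:anti} to each term. In case (ii), \eqref{eq:triple} restricts the indices to $x_{s_1}+x_{s_3}-x_{s_2-1}-x_{s_2+1}=O(1/M)$, and Lemma~\ref{lem:anti} applies again.
\end{proof}

Call a power $U^t$ \emph{long} if $\log^2N\le t\le n$.

\begin{lem}\label{lem:long}
Let $U^t$ be long.
\begin{enumerate}[(i)]
\item Let $Y_1,Y_2$ be oriented monomials, possibly with restricted indices, or deterministic contractions. If $\Gamma(Y_2)+\Gamma(Y_1^*)\prec n^C\sqrt{N/M}$, then $\|Y_2U^tY_1\|\prec n^{C'}M^{-1/2}$.
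\item For $0\le t'\le n$, $\|\cD(U^t\otimes U^{t'})\cD\|\prec n^CM^{-1/2}$.
\end{enumerate}
\end{lem}

By Lemma~\ref{lem:words}(ii), the hypothesis on $Y_2$ holds if $Y_2$ is an unrestricted monomial with an in-leg. Likewise, the hypothesis on $Y_1$ holds if it has an out-leg.

\begin{proof}
Insert in $U^t$ legs $\chi$ at $2JL_0$ triples of consecutive times, spaced $m$ apart. Here $L_0=\lceil T/m\rceil+1$, and $J$ is a constant. Group the triples into $2J$ blocks of $L_0$. Each block $S$ has $\Gamma_0(S)\le CN^{-1/2}$ by Lemma~\ref{lem:meas}(i). Fix an orientation of the new legs.

Suppose first that some block has constant orientation. If it is ``out'', Lemma~\ref{lem:words} bounds the norm by $CN^{-1/2}\Gamma(Y_2)$. If it is ``in'', take adjoints. In (ii), the operator is the composition of the word $HU^tH$ on the first tensor factor with a contraction on the second. We may take the two shared indices both ``in'' or both ``out'' for the first word, so the same bound applies.

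Suppose now that no block has constant orientation. We show that the subword $Y$ formed by all the blocks has norm $O(1/N)$. Each block contains either a triple of mixed orientation, or two adjacent triples of opposite constant orientations. In the first case, \eqref{eq:triple} confines the minority index to $O(1)$ values, given the other two. In the second case, insert $\sum\chi_i$ at the intermediate times and iterate \eqref{eq:triple}. An index of one triple is then confined to $C^m\le M^{1/10}$ values, given the other triple.

Select one such index in every second block, and write $Y=\sum_{\mathbf i}Y_{\mathbf i}$ according to the values $\mathbf i$ of the $J$ selected indices. Up to negligible terms, each tuple of in-indices is compatible with at most $M^{J/10}$ values of $\mathbf i$. The same is true of each tuple of out-indices. Hence $\|Y\|\le M^{J/10}\max_{\mathbf i}|Y_{\mathbf i}|$ up to a negligible error. Since $|\chi_i|^2\le CN/M$, Lemma~\ref{lem:words}(iii) applied to the intervening blocks gives $|Y_{\mathbf i}|^2\le C_JNM^{-J}$. Taking $J>4/\delta$ completes the proof.
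\end{proof}

\subsection{The diagonal approximation}
Let $\cU^{t,t'}(Z)=U^tZU^{-t'}$.

\begin{lem}\label{lem:diag}
\begin{enumerate}[(i)]
\item For $\log^3N\le t,t'\le n$, $\|\cD^\circ\cU^{t,t'}\cD^\circ\|$ is small.
\item For $1\le t,t'\le n$, $\tr(AU^tAU^{-t'})-\delta_{tt'}\cC_a(t)$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
We call $U^t$ and $U^{t'}$ the left and right strands. A \emph{rung} $(s,s')$ is a summed pair of letters $H$, at time $s$ on the left and time $s'$ on the right. Let $\cK$ be either $\cD^\circ\cU^{t,t'}\cD^\circ$ or $\tr(A\,\cU^{t,t'}(A))$, with some rungs inserted.

In case (i), $\cD^\circ=\cD(1-\Omega)$. So, apart from two projections, $\cK$ is a composition of a left and a right monomial, each beginning and ending with a letter. We may take all shared indices ``out'' on one strand and ``in'' on the other, in either order. It therefore suffices to show that one strand is small in one of these two orientations.

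\emph{Step 1: adding a rung.} Let $u_x$ be $\cK$ with $H_x$ inserted at time $s$ on the left. In case (i) assume $|s-t/2|\le2T$. Then
\begin{equation}\label{eq:ibp}
\frac1i\sum_x\frac{\partial u_x}{\partial g_x}=\varpi_s\cK+\sum_{s_1\ne s}\varpi_{s_1}\cK[\text{left chord }(s,s_1)]-\sum_{s'}\varpi_{s'}\cK[\text{rung }(s,s')],
\end{equation}
where $\varpi$ is $1/2$ at the ends of a strand and $1$ elsewhere.

Both orientations of $(u_x)$ have norm $\prec\phi:=n^CM^{-1/2}$. In case (i), give the shared indices of the left strand the orientation opposite to $x$, and use Lemma~\ref{lem:long}(i). In case (ii), use $|\tr Z|\le N^{-1/2}|Z|$ and Lemma~\ref{lem:words}(ii).

This makes the left side of \eqref{eq:ibp} small. Indeed, let $g'$ be an independent Gaussian vector with variance $\tau=\phi/n^2$ in each coordinate. Integration by parts gives
\[
\tau^{-1}\E_{g'}\sum_xg'_xu_x(g+g')=\E_{g'}(\dv u)(g+g')=\dv u(g)+O_\prec(n^2\sqrt\tau).
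\]
Given $g+g'$, the vector $g'$ is Gaussian with variance at most $\tau$ and mean $O(\tau/M^2)(g+g')$. By \eqref{eq:khin} and Jensen's inequality, the left side is $\prec\phi/\sqrt\tau+1/M$. Thus $\|\dv u\|\prec n\sqrt\phi$.

The chord terms in \eqref{eq:ibp} are small too. In case (ii), use Lemma~\ref{lem:L2}(i) and the Cauchy--Schwarz inequality. In case (i), a long power separates the chord from one of the end letters, and Lemmas~\ref{lem:L2}(i) and \ref{lem:long}(i) apply. Hence
\begin{equation}\label{eq:rung}
\varpi_s\cK=\sum_{s'}\varpi_{s'}\cK[\text{rung }(s,s')]+\text{small}.
\end{equation}

\emph{Step 2: rungs are consecutive.} Apply \eqref{eq:rung} at successive times $s$. Let the last three rungs end on the right at times $s_1,s_2,s_3$. By \eqref{eq:triple} on the left strand, we may restrict their indices to classical triples. We claim that the term is small unless $\{s_1,s_3\}=\{s_2-1,s_2+1\}$. Inductively, if there are earlier rungs, their right ends form a consecutive block with $s_1,s_2$.

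In case (ii) the claim follows from Lemma~\ref{lem:L2}(ii). In case (i) we use only $T+1$ rungs, so the right strand contains a long power between two adjacent letters. If all three legs lie on one side of it, use Lemmas~\ref{lem:L2}(ii) and \ref{lem:long}(i), with the end letter on the other side. Otherwise one of the three is the only rung on its side. After taking adjoints if necessary, it is the later one, and we orient all legs ``out''. The earlier indices confine its index to $O(1)$ cells. The norm is then at most $C\max_{i,i'}\|\mathbf 1_{I_i}U^{t''}\mathbf 1_{I_{i'}}\|$, with $U^{t''}$ long. This is small by Lemma~\ref{lem:long}(i).

\emph{Step 3: conclusion in case (i).} Start at $s=\lfloor t/2\rfloor$ and add $T+1$ rungs. There are $O(n^3)$ small terms. In each of the $O(n)$ remaining terms, the right ends are consecutive and either increasing or decreasing.

An increasing ladder is $\cD(\cU\cD)^T=\Omega+O(N^{-10})$. The term is then bounded by $N^{-1/2}|\cD^\circ(U^k)|+O(N^{-10})$ for some $|k|\le n$. The first summand vanishes for $k=0$, and is small otherwise by Lemma~\ref{lem:L2}(i). If the increasing ladder is $Z\mapsto\sum S_xZS_x^*$, then the decreasing one is $Z\mapsto\sum S_xZ\overline{S_x}$, because $U$ is symmetric. Comparing entries shows that this is $Z\mapsto Z^{\mathsf T}/N$ up to $O(N^{-8})$, which is small.

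\emph{Step 4: conclusion in case (ii).} Assume $t'\le t$. Up to an error $O(\sqrt N/r)$ in $|\cdot|$, both $A$ and $\cU(A)$ have frequencies $O(r)$. So we may insert the rungs $(0,0)$ and $(1,1)$ at the outset. By Step 2, only the rung $(s,s)$ survives at each later $s$. If $t'>T$, the result is small by Lemma~\ref{lem:meas}(i), and so is $\cC_a(t)$. If $t'\le T$ and $t'<t$, nothing survives at $s=t'+1$. If $t'=t\le T$, Lemma~\ref{lem:meas}(iii) applies.
\end{proof}

\subsection{Resolvent estimates}\label{sub:res}
For $0<y\le1$ and $z=e^{-y-iE}$, define
\[
R=(1-zU)^{-1},\quad R'=R-1,\quad G=R-\tfrac12,\quad P=G+G^*,\quad w=\big((1-zU)^*(1-zU)\big)^{-1/4}.
\]
The eigenvalues of $P$ are $P_y(\lambda_j-E)$. Subscripts refer to different values of $E$ at the same \emph{scale} $y$. By the spectral theorem,
\begin{equation}\label{eq:wP}
P\asymp yw^4\le Cw^2,\qquad w^2\le\int P(e^{-y-iE'})\,d\pi(E')
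\end{equation}
for a positive measure $\pi$ of mass $O(1+\log\frac1y)$. Each of $R,R'$ and their adjoints has the form $wQw$, where $Q$ denotes any bounded function of $U$.

A word is \emph{proper} if no chord has adjacent ends enclosing a single factor $R$. In other words, $\Phi(R')$ is allowed and $\Phi(R)$ is not. Consider proper words $Y=VF_1V\cdots F_{k-1}V$ with $F_i\in\{R_i,R_i'\}$. Their \emph{normalization} is
\[
y^{k/2}w_0Yw_k=XQX\cdots QX,\qquad\text{with letters }X=\sqrt y\,w_iVw_{i+1}.
\]
A \emph{valley} is such a word with two letters labeled (in, out). It is either $VFV$ with two legs, or $\Phi(R')$. Every proper word beginning with ``in'' and ending with ``out'' contains a valley.

We use the following control parameters at scale $y$. Each includes a supremum over all the energies involved.
\begin{itemize}[leftmargin=*]
\item $\Lambda$ is the size of the letter $\sqrt y\,w_1Vw_2$.
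\item $\theta$ is the largest norm of a normalized valley.
\item $\theta_3$ is the largest norm of a normalized proper word labeled (in, in, out), (in, out, out) or (in, out, in, out). A word with two valleys contains one of these.
\item $\eps=y\|(w_1\otimes w_2)\Phi^\circ(w_3\otimes w_4)\|$.
\item $\gamma=N^{-1/2}\Gamma_0(w_1Vw_2)$ and $\mu=|\tr R'|$.
\end{itemize}
A \emph{string} with $k\ge0$ letters is a proper word $\Sigma=F_0VF_1\cdots VF_k$, with all $F_i\in\{R,R'\}$ at the same $z$. It is \emph{charged} if some $F_i$ is $R'$. Finally, put $\mathfrak s(z)=\frac12\cC_a(0)+\sum_{t\ge1}z^t\cC_a(t)$.

\begin{prop}\label{prop:init}
For $n^{-1/2}\le y\le1$ the following hold.
\begin{enumerate}[(i)]
\item $\Lambda\prec1$, $\theta_3+\eps\prec\sqrt y$, and $\gamma$ is small. In the power series of a valley, the terms of degree at least $\log^2N$ have a small sum.
\item Let $\Sigma,\Sigma'$ be strings with a fixed total number $k$ of letters, possibly joined by chords, and suppose one of them is charged. Let each of $J,J'$ be $I$, $A$ or a leg $V$. Then $y^{k/2}|\Tr(J\Sigma J'\Sigma')|\prec N^{1/4}$.
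\item $\tr(G_1AP_2A)=\mathfrak s(z_1e^{iE_2})+O_\prec(y)$.
\end{enumerate}
\end{prop}

Since $I=R-R'$, (ii) includes $\Tr(J\Sigma)$ for charged $\Sigma$.

\begin{proof}
Truncating resolvents at degree $n$ has a negligible effect.

(i) Expand a valley, or a word in the definition of $\theta_3$, in powers of $U$. Replace $V$ by $H$. For a chord this causes an error $O(1/M)$ in each term. Cut any term containing a long power as $Y_2U^tY_1$. Either the first letter is an in-leg of $Y_2$, or $Y_2$ begins with $\cD(U^{t'})$ for some $t'\ge1$. The corresponding alternative holds for $Y_1$. By Lemmas~\ref{lem:L2}(i) and \ref{lem:long}(i), the term is small.

The other $O(\log^6N)$ terms are bounded. The words are thus $\prec1$ before normalization, which gives $\theta_3\prec\sqrt y$. By \eqref{eq:wP} we also get $\|\Phi(w^2)\|+\|\cD(w^2)\|\prec1$, so $\Lambda\prec1$. Trivially $\gamma\le Cy^{-1}M^{-1/2}$.

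Let $\cM=(\cD^\circ)^{1/2}$. Up to a small error, $\eps\prec y\sup\|\cM(P_1\otimes P_2)\cM\|$. Expand both $P$'s in powers of $U$. We have $\|\cM Y\cM\|^2\le\|\cD^\circ Y\cD^\circ\|\,\|Y\|$ by interpolation. The terms with both exponents at least $\log^3N$ in modulus are therefore $\prec(n^CM^{-1/4})^{1/2}$, by Lemmas~\ref{lem:long}(ii) and \ref{lem:diag}(i), and their sum is $\prec1$. For each of the remaining exponents $t$,
\[
\|\cM(P\otimes U^t)\cM\|\le C\Big\|\sum_xwH_xw\otimes H_x\Big\|\le C\|w\cD(w^2)w\|^{1/2}\prec y^{-1/2}.
\]
Hence $\eps\prec\sqrt y$.

(ii) Split each resolvent at degree $2T$. Suppose first that all factors have degree below $2T$. There are polylogarithmically many such terms, each of total degree between $1$ and $O(\log N)$. Expand $A$ and the chords in the $\hat e_\xi$, with summable coefficients, and insert a dense set of legs at polylogarithmic cost. The squared Euclidean norm of the trace is then at most a constant times the trace of a measured evolution. This is $O(r^2)$ by Lemma~\ref{lem:meas}(ii).

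Otherwise, expand only the first factor of high degree, and insert in it a block $S$ of legs with $\Gamma_0(S)^2\le2/N$. The cost is $n^C$, with $C$ independent of $k$. Since $\Lambda\prec1$, the rest $Y$ of the cyclic word satisfies $y^{k/2}|Y|\prec n^C\sqrt N$, again with $C$ independent of $k$. Lemma~\ref{lem:words}(iii) bounds the contribution by $n^{C}$.

(iii) Use Lemma~\ref{lem:diag}(ii) for the terms with exponents of opposite signs, and (ii) for the other nonconstant terms.
\end{proof}

\section{Flow to the level spacing}\label{sec:flow}

\subsection{The hierarchy of strings}
Replace $W$ in \eqref{eq:model} by $W+\sum_x\beta_x(s)V_x$, $0\le s\le1$, and call the result $U_s$. Up to a scalar phase, each $U_s$ is again of the form \eqref{eq:model}. Conversely, any matrix \eqref{eq:model} arises in this way at any prescribed time. In particular, Section~\ref{sec:phase} applies at all times.

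Along a \emph{characteristic} $z_s=z_0e^{s/2}$, the scale decreases at speed $1/2$. The derivative of $U$ in the direction $V_x$ is $\partial_xU=\frac i2(V_xU+UV_x)$. Using $\Phi(R)=1+\Phi(R')$ and $z\partial_zR=RR'$, It\^o's formula gives
\begin{equation}\label{eq:ito}
dR=dR'=\frac i2\sum_x(RV_xR'+R'V_xR)\,d\beta_x+\Big(\frac14R'-G\,\Phi(R')\,G\Big)ds .
\end{equation}
Since $G=(R+R')/2$, the differential of a charged string consists of charged strings. They have one more leg in the martingale term. In the drift they have one more chord, or the same number of letters.

\begin{lem}\label{lem:taylor}
Let $\cL$ be a linear map on matrices, fixed at the initial time of a characteristic, and let $\phi(y)$ be deterministic and nonincreasing. Consider, for all charged strings with $k$ letters and all orientations, the bound
\begin{equation}\label{eq:taylor}
y^{k/2}\|\cL\Sigma\|\prec\phi(y).
\end{equation}
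Suppose it holds at the initial time for $k<k_1$, and at all times for $k\in\{k_1,k_1+1\}$. Then $\|\cL R'\|\prec\phi(y)$ at all times. The same is true up to a stopping time.
\end{lem}

\begin{proof}
We prove \eqref{eq:taylor} by downward induction on $k$. By \eqref{eq:mart}, the martingale term is $\prec\phi(y)(\int_y^1u^{-k-1}du)^{1/2}$. The terms with a new chord are $\prec\phi(y)\int_y^1u^{-k/2-1}du$. Both are $\prec\phi(y)y^{-k/2}$. Gronwall's inequality absorbs the terms with $k$ letters.
\end{proof}

We next bound long strings. Write
\[
\cT=y(w_1\otimes w_2)\Phi(w_3\otimes w_4)=\sum_xX_x\otimes X_x'=\cT^\circ+\Pi,\qquad\Pi(Z)=y\,w_1w_2\tr(w_3w_4Z).
\]
Then $\|\cT^\circ\|\le\eps$. If $\mu\le1$, \eqref{eq:wP} gives
\begin{equation}\label{eq:wnorm}
\tr w^2\prec1,\qquad|w_1w_2|^2\le CN/y,\qquad\|\Pi\|\le C.
\end{equation}
If moreover $\Lambda\prec1$, then $\cT$, $\Pi$, $\cT^\circ$ and their adjoints are also $\prec1$ as maps for the operator norm on matrices.

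We say that $U$ is \emph{regular} at scale $y$ if $\Lambda\prec1$ and, for some fixed $\alpha>0$,
\begin{equation}\label{eq:reg}
\theta_3+\eps+\gamma+\mu\prec N^{-\alpha},\qquad y^{1+k/2}\|\tr(\Sigma\Sigma')\|\prec N^{-\alpha}.
\end{equation}
Here $\Sigma,\Sigma'$ are any oriented strings at the same $z$, with $k$ letters in total and possibly joined by chords. The trace is an operator on the leg indices. For a string write $y^{k/2}\Sigma=w\hat\Sigma w$, so that $\hat\Sigma=QXQ\cdots XQ$.

\begin{lem}\label{lem:term}
Suppose $U$ is regular at scale $y\ge1/N$. There are $k_0,k_1$, depending only on $\alpha$, with the following properties.
\begin{enumerate}[(i)]
\item A subword $S=XQ\cdots QX$ of $\hat\Sigma$ consisting of $k_0$ legs has $\Gamma_0(S)\prec(Ny)^{-1/2}$.
\item An oriented string with $k_1$ or $k_1+1$ letters either has $\|\hat\Sigma\|\prec N^{-10}$, or contains a \emph{run}, that is, $k_0$ consecutive legs with the same orientation.
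\end{enumerate}
\end{lem}

\begin{proof}
(i) The channel of $S$ is a product of $k_0$ factors $\cT$ and of maps $Z\mapsto QZQ^*$. Expand $\cT=\cT^\circ+\Pi$. A term containing $\Pi$ has the form $Z\mapsto Y_1\Tr(Y_2Z)/Ny$ with $\|Y_1\|,\|Y_2\|\prec1$. Its Choi matrix has norm $\prec1/Ny$. The Choi matrix of the remaining term has norm $\prec N\eps^{k_0}$.

(ii) Suppose first that there are many chords. By Ramsey's theorem, a large number $J$ of them are pairwise disjoint, pairwise nested, or pairwise crossing. Disjoint chords each enclose a valley, so in the first case $\|\hat\Sigma\|\prec\theta_3^{\lfloor J/2\rfloor}$.

In the other two cases, cut $\hat\Sigma=Y_LY_R$ so that all $J$ chords are cut. With the chords summed and the legs oriented ``out'', comparison with Euclidean norms shows that $\|\hat\Sigma\|$ is at most $N^{3/2}$ times the norm of $Y_L\otimes Y_R^{\mathsf T}$. The same bound holds with $Y_L\otimes Y_R$. We use the former for nested chords and the latter for crossing chords.

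All $X_x$ and $Q$ are symmetric. In either case the operator is therefore a composition $\cM_J\cT\cdots\cM_1\cT\cM_0$. Each $\cM_i$ multiplies on the left and right by words $QX\cdots XQ$, and creates or contracts the other indices. Now $\Pi\cM_i\Pi$ is $\Pi$ tensored with a trace $y^{1+k/2}\tr(\Sigma'\Sigma'')$ as in \eqref{eq:reg}. Hence $\|\cT\cM_i\cT\|\prec N^{-\alpha}$, and $\|\hat\Sigma\|\prec N^{3/2-\alpha\lfloor J/2\rfloor}$.

If there are not many chords and $k_1$ is large, there is a long stretch of consecutive legs. It contains either a run or many valleys. Many valleys again give a high power of $\theta_3$.
\end{proof}

The $V_x$ commute, so $\theta$ is of order one at scale $1$. The first use of the flow is to make it small. Put $\eta=n^{-1/2}$.

\begin{lem}\label{lem:theta}
At scale $\eta$, $\theta\prec n^{-1/8}$.
\end{lem}

\begin{proof}
Run the flow from scale $\sqrt\eta$ to scale $\eta$. Proposition~\ref{prop:init} gives regularity throughout. For the trace in \eqref{eq:reg}, the term of degree zero in $U$ is $O(y)$, and part (ii) bounds the rest.

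By Proposition~\ref{prop:init}(i), it suffices to treat one term $Y=VU^tV$ of a valley, with $t<\log^2N$. During the flow $Y$ changes by $O_\prec(\eta^{1/4})$, so we freeze it at the initial time. We have $\Gamma(Y^*)\prec n^C\sqrt{N/M}$, because of an in-leg or by Lemma~\ref{lem:L2}(i).

Apply Lemma~\ref{lem:taylor} to $\cL Z=Y^*ZY$, with $\phi=\eta^{-1/2}$. The initial bounds follow from $\Lambda\prec1$. A string with an ``out'' run contributes $\prec y^{-1}(Ny)^{-1/2}\Gamma(Y^*)$, by Lemmas~\ref{lem:words} and \ref{lem:term}, and this is small. For an ``in'' run, take adjoints. Thus $\|Y^*PY\|\prec\eta^{-1/2}$ at the final time. By \eqref{eq:wP}, $\eta\|w_1Yw_2\|\le C\sqrt\eta\,\|w_1Y\|\prec\eta^{1/4}$.
\end{proof}

\subsection{Three auxiliary facts}
\subsubsection{Products of resolvents} Let $\cL$ be a polynomially bounded linear map with $\|\cL R'\|+\|\cL R'^*\|\le\phi$ at all energies, where $\phi\ge N^{-C}$. If $F_1,F_2$ are resolvents $R,R'$ or their adjoints, then
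\begin{equation}\label{eq:prod}
\|\cL(yF_1F_2)\|\prec\phi+\|\cL I\|.
\end{equation}
If neither or both are adjoints, $\|\cL I\|$ may be replaced by $y\|\cL I\|$.

The mixed case follows from $R_1R_2^*=(G_1+G_2^*)/(1-z_1\bar z_2)$. For the other case, $R_1R_2$ is the average of $R^2=1+R'+z\partial_zR'$ over the segment $[z_1,z_2]$. By the three circles theorem, $\|\cL R'\|\le C\phi$ persists up to the radius $e^{-y(1-1/\log N)}$. Cauchy's estimate gives $y\|\cL\partial_zR'\|\le C\phi\log N$.

\subsubsection{Comparison of weights} Suppose $\Lambda\prec1$ at time $s'$, at all scales at least $t$. Then for $0\le s-s'\le2t$, the weights at scale $t$ and at the same energy satisfy
\begin{equation}\label{eq:weights}
\|w(U_s)w(U_{s'})^{-1}\|+\|w(U_{s'})w(U_s)^{-1}\|\prec1.
\end{equation}
Indeed, the noise increment has norm $\prec\sqrt t$. By \eqref{eq:mart} and a second order expansion, $\|w(U_s-U_{s'})w\|\prec\sqrt{t/y}$ for $w=w(U_{s'})$ at any scale $y\ge t$. For $y\ge N^\epsilon t$, a Neumann series gives $P(U_s)\le Cw(U_{s'})^2$.

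Now $w^2$ at scale $y$ is at most a constant times the sum of $P$ over the dyadic scales in $[y,1]$. This proves the first bound at all scales $y\ge N^\epsilon t$. The perturbation is then also small relative to $w(U_s)$, and the same argument gives the second bound. Passing from $N^\epsilon t$ to $t$ costs at most $N^\epsilon$.

\subsubsection{First order terms} By \eqref{eq:ito}, for $F=P$ or $G$ the following hold.
\begin{enumerate}[(a)]
\item The martingale coefficient $\partial_xF$ is a sum of terms $y^{-1/2}wQX_xQw$.
\item The drift of $F$ is $y^{-1}wYw$ with $\|Y\|\le C(\theta+y)$.
\item The covariation of $F_1$ and $F_2$ is a sum of terms $y^{-1}(w_1\otimes w_2)\cQ\cT\cQ(w_1\otimes w_2)$, where $\cQ=Q\otimes Q$.
\end{enumerate}
For a scalar quantity, the quadratic variation is the square of the largest derivative in a direction $V_u=\sum u_xV_x$, with $u$ a real unit vector. By \eqref{eq:wP} and $P=R+R'^*$, the corresponding $X_u=\sqrt y\,wV_uw$ satisfies
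\begin{equation}\label{eq:Xu}
\|X_u\|^2=y\|wV_uw^2V_uw\|\prec\theta.
\end{equation}

\subsection{The main estimate}
We compare the covariance of the $V_x$ with that of the GOE. Define $\Delta\in(\C^N)^{\otimes4}$ by
\[
\Delta_{jklm}=\sum_x(V_x)_{jk}(V_x)_{lm}-\frac{\delta_{jl}\delta_{km}+\delta_{jm}\delta_{kl}}N,\qquad
\varrho=\sup N^{-1}|(w_1\otimes w_2\otimes w_3\otimes w_4)\Delta|.
\]
The formula for $\Delta$ is the same in every real orthonormal basis.

\begin{prop}\label{prop:flow}
Fix $0<\nu<\kappa/10$, and put $d=N^\nu$. At scale $d/N$,
\[
\Lambda\prec1,\qquad\mu\prec d^{-1},\qquad\theta\prec d^{-0.9},\qquad\eps\prec d^{-0.15},\qquad\gamma^2+\varrho\prec d^{-1.9}.
\]
\end{prop}

\begin{proof}
Realize $U$ as $U_{2\eta}$. We prove the bounds on the whole region
\[
0\le s\le2\eta,\qquad\max(d/N,\ \eta-s/2)\le y\le\eta.
\]
Every characteristic enters this region at scale $\eta$. There the bounds hold by Proposition~\ref{prop:init}, Lemma~\ref{lem:theta}, and the trivial estimate $\varrho\le C\eta^{-2}M^{-1/2}$.

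Stop at the first time when $\theta+\eps+\mu\ge d^{-0.1}$ or $\gamma\ge d^{-0.9}$ for some $y$ in the region. The claimed bounds are strictly better than these thresholds. By continuity, it suffices to prove them up to the stopping time.

\emph{Step 1: regularity.} We have $\Phi(P)=1+\Phi(R')+\Phi(R')^*$, so \eqref{eq:wP} gives $\Lambda\prec1$. Hence $\theta_3\prec\theta$. The trace in \eqref{eq:reg} is $y\tr(w^2\hat\Sigma w^2\hat\Sigma')$. If there is an in-leg, Lemma~\ref{lem:words}(ii) bounds it by
\[
\frac yN\,|w^2|\;\Gamma(\hat\Sigma w^2\hat\Sigma')\prec\frac yN\sqrt{\frac Ny}\;\frac{\gamma\sqrt{Ny}}y=\gamma .
\]
For an out-leg, take adjoints. If there are no letters, it is $\prec\mu+y$ by \eqref{eq:prod}. If there are only chords, it is $\prec\|\hat\Sigma\,yw^2\,\hat\Sigma'\|$. This word contains a valley, possibly with $yFF'$ in the middle in place of $F$. By \eqref{eq:prod} it is $\prec\theta+y$. So $U_s$ is regular.

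\emph{Step 2: traces.} Apply Lemma~\ref{lem:taylor} to $\cL Z=\Tr(JZ)$, where $J$ is $I$, $A$ or a leg $V$. The initial bounds are Proposition~\ref{prop:init}(ii). A string with a run contributes $\prec(Ny)^{-1/2}|wJw|$, by Lemmas~\ref{lem:words} and \ref{lem:term}. By \eqref{eq:wP},
\begin{equation}\label{eq:VHS}
|w_1Vw_2|^2\prec\sup_{E_3}y\Tr(w_3^4\Phi(w_2^2))\le\Lambda^2\sup_{E_3}\Tr w_3^2\prec N.
\end{equation}
We obtain
\begin{equation}\label{eq:traces}
\mu\prec\frac1{Ny}+N^{-3/4},\qquad|\Tr(VR')|\prec y^{-1/2}+N^{1/4},\qquad|\Tr(AR')|\prec\sqrt{\phi/y}+N^{1/4}.
\end{equation}
The last bound holds for any constant $\phi\ge1$ such that $|w_1Aw_2|^2\prec N\phi$ on the region.

\emph{Step 3: the bound on $\theta$.} Fix $\epsilon>0$, and cut a characteristic into $O(1/\epsilon)$ stages. In a stage starting at scale $t$, the scale stays in $[N^{-\epsilon}t,t]$. Denote the weights and parameters at the start of the stage by $\bar w,\bar\theta,\bar\eps$. By \eqref{eq:weights} and monotonicity in the scale,
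\begin{equation}\label{eq:stage}
\|\bar ww^{-1}\|\prec1,\qquad\|w\bar w^{-1}\|\prec\sqrt{t/y}.
\end{equation}
Apply Lemma~\ref{lem:taylor} to $\cL Z=t\bar w_1VZV\bar w_2$, with the two letters forming either an (in, out) pair of legs or a chord. Each initial word contains a valley, and so is $\prec\bar\theta$.

For a string with an ``out'' run, cut just after the run. The first letter is an in-leg of the left piece. By \eqref{eq:stage} and Lemmas~\ref{lem:words} and \ref{lem:term}, the contribution is
\[
\prec N^\epsilon(Ny)^{-1/2}\gamma\sqrt{Ny}\le N^\epsilon d^{-0.9}.
\]
An ``in'' run is symmetric. For a pair of legs we also have $\|\cL I\|\le2\bar\theta$, which handles $R=1+R'$. Using \eqref{eq:stage} again, $\theta\prec\bar\theta+N^\epsilon d^{-0.9}$. The number of stages is bounded and $\epsilon$ is arbitrary, so $\theta\prec d^{-0.9}$.

\emph{Step 4: the bound on $\eps$.} As in \eqref{eq:VHS}, $|w_3\Phi(R')w_4|^2\prec y(\theta/y)^2\sup\Tr w^2$. With \eqref{eq:wnorm} and \eqref{eq:prod}, this gives
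\begin{equation}\label{eq:ZHS}
|w_3\Phi^\circ(yF_1F_2)w_4|\prec d^{-0.9}\sqrt{N/y}.
\end{equation}
Within a stage, put
\[
\cJ=t^2(\bar w_3\otimes\bar w_4)\Phi^\circ(P_1\otimes P_2)\Phi^\circ(\bar w_3\otimes\bar w_4).
\]
Initially $\|\cJ\|\le C\bar\eps^2$. At all times $\eps^2\prec\sup\|\cJ\|$, by \eqref{eq:wP} and \eqref{eq:stage}. In $d\cJ$ we replace the outer weights by the current ones, at a cost $N^{2\epsilon}$. Each term is then enclosed between two factors $\cT^\circ$.

Consider a martingale term with the new leg ``out''. It contains $\cT^\circ(QX\otimes1)$. In $\cT(QX\otimes1)$, create the summed index on the second tensor factor first. The first factor is then a valley, so this operator is $\prec\theta$. Also $\|\Pi(QX\otimes1)\|\le C\gamma$. The other orientation is symmetric. The martingale coefficient is therefore $\prec N^{2\epsilon}y^{-1/2}d^{-0.9}$.

The drift (b) is $\prec N^{2\epsilon}y^{-1}d^{-0.9}$. The covariation (c) involves $\cT^\circ\cQ(\cT^\circ+\Pi)\cQ\cT^\circ$, which is $\prec\eps^3+d^{-1.8}$ by \eqref{eq:ZHS}. Integrating gives $\eps^2\prec\bar\eps^2+N^{2\epsilon}d^{-0.3}$. Hence $\eps\prec d^{-0.15}$.

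\emph{Step 5: the bounds on $\varrho$ and $\gamma$.} Follow the scalar
\[
N^{-2}\langle\Delta,(P_1\otimes P_2\otimes P_3\otimes P_4)\Delta\rangle
\]
along whole characteristics. Its supremum is comparable to $\varrho^2$ up to logarithms. Suppose $\varrho^2\prec\phi$ on the region. By (a)--(c) and \eqref{eq:Xu}, all terms except those containing $\Pi$ integrate to $O_\prec(d^{-0.15}\phi)$.

A term containing $\Pi$ is at most $y^{-1}$ times the square of
\begin{equation}\label{eq:contr}
\sup N^{-1}(Ny)^{-1/2}|w_3\Delta[Y]w_4|,\qquad Y=yF_1F_2,
\end{equation}
where $\Delta[Y]$ is the contraction of two indices of $\Delta$ with $Y$. As $Y$ is symmetric, this contraction is either
\[
\Phi^\circ(Y)-Y/N\qquad\text{or}\qquad\sum_x\Tr(V_xY)V_x-2Y/N.
\]
In \eqref{eq:contr}, the terms $Y/N$ contribute $O((Ny)^{-2})$. The term $\Phi^\circ(Y)$ contributes $\prec d^{-0.9}/Ny$, by \eqref{eq:ZHS}. The last sum contributes $\prec\gamma/Ny+N^{-1/4}$, by \eqref{eq:traces} and \eqref{eq:prod}. Here we use $\Tr V_x=0$.

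So \eqref{eq:contr} is $\prec d^{-1.9}$, and $\varrho^2\prec d^{-3.8}+d^{-0.15}\phi$. Iteration gives $\varrho\prec d^{-1.9}$.

Finally, $\gamma^2$ is at most, up to logarithms, the supremum of
\[
N^{-1}\Big\|(P_1\otimes P_2)^{1/2}\sum_x|V_x\rangle\langle V_x|\,(P_1\otimes P_2)^{1/2}\Big\|.
\]
The sum is $\Delta$ plus an operator of norm at most $2/N$. Hence $\gamma^2\prec\varrho+(Ny)^{-2}\prec d^{-1.9}$.
\end{proof}

\subsection{The observable}

\begin{prop}\label{prop:obs}
Let $d$ be as in Proposition~\ref{prop:flow}. There is $c>0$ such that at scale $y=d/N$,
\begin{align}
\sqrt N\tr(AP)&\prec d^{-1/2},\qquad\tr(P_1AP_2A)=\cS_a(E_1-E_2)+O_\prec(d^{-c}),\label{eq:two}\\
y\tr(P_1AP_2AP_1AP_4A)&=\cS_a(E_1-E_2)\,\cS_a(E_1-E_4)+O_\prec\Big(d^{-c}+\frac y{|1-z_2\bar z_4|}\Big).\label{eq:four}
\end{align}
\end{prop}

\begin{proof}
We work in the region of the previous proof. Suppose $|w_1Aw_2|^2\prec N\phi$ there, with $\phi\ge1$, and follow $\tr(G_1AP_2A)$. As in Step 5, the terms without $\Pi$ integrate to $O_\prec(d^{-0.15}\phi)$. The terms with $\Pi$ are at most
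\[
Cy^{-2}\sup|\tr(A\,yF_1F_2)|^2\prec y^{-1}(\phi\,d^{-2}+N^{-1/2}),
\]
by \eqref{eq:traces} and \eqref{eq:prod}. Iteration allows $\phi=1$. By Proposition~\ref{prop:init}(iii), on the whole region
\begin{equation}\label{eq:twoG}
\tr(G_1AP_2A)=\mathfrak s(z_1e^{iE_2})+O_\prec(d^{-0.15}).
\end{equation}
Together with \eqref{eq:traces}, this proves \eqref{eq:two}.

Let $\cJ$ be the trace in \eqref{eq:four}. Write $\hat A$ for any matrix $\sqrt y\,w_iAw_j$, and put $\mathfrak b=\sup\|\hat A\|_4^4/Ny$, with the Schatten norm. By \eqref{eq:wP} and the triangle inequality, $\mathfrak b\prec\sup y|\cJ|$. The initial value of $\cJ$ is $O(\eta^{-4})$.

The martingale coefficient of $\cJ$ is $\prec y^{-3/2}\theta^{1/2}\mathfrak b$, and the drift (b) is $\prec y^{-2}(\theta+y)\mathfrak b$. A covariation term has the form $y^{-2}(Ny)^{-1}\Tr(Y_1\cT(Y_2))$, where $Y_2$ contains one or two factors $\hat A$ and $Y_1$ contains the rest. By interpolation, $\cT^\circ$ has norm $\prec\eps^{1/2}$ for $\|\cdot\|_4$. So $\cT^\circ$ contributes $\prec y^{-2}\eps^{1/2}\mathfrak b$. If $Y_2$ contains one $\hat A$, then $\Pi$ contributes $\prec y^{-2}d^{-1}\mathfrak b^{1/2}$, by \eqref{eq:traces}, \eqref{eq:prod} and H\"older's inequality.

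It remains to evaluate $\Pi$ for the two pairs of opposite $P$'s. We have
\[
\partial_xP=i(GV_xG-G^*V_xG^*),\qquad G_iG_j^*=\frac{1+z_i\bar z_j}{2(1-z_i\bar z_j)}(G_i+G_j^*)-\frac14 .
\]
By \eqref{eq:twoG} and the Cauchy estimate used for \eqref{eq:prod}, $\tr(G_iG_jAPA)\prec d^{-0.15}/y$. The two copies of $P_1$ therefore contribute
\[
2\tr(G_1G_1^*AP_2A)\tr(G_1G_1^*AP_4A)+O_\prec(d^{-c}y^{-2})=\frac{\cS_a(E_1-E_2)\cS_a(E_1-E_4)+O_\prec(d^{-c})}{2y^2}.
\]
The pair $P_2,P_4$ contributes $O_\prec(|1-z_2\bar z_4|^{-2}+d^{-c}y^{-2})$.

Integrate, using $ds=-2\,dy$. Iteration first gives $\mathfrak b\prec1+y\eta^{-4}$, and then \eqref{eq:four} follows.
\end{proof}

\section{Gaussian fluctuations}\label{sec:gauss}

\subsection{Estimates in the eigenbasis}
Fix $d=N^{\kappa/20}$ and $\ell=d^{1/100}$. Take a real orthonormal eigenbasis of $U$. With differences of eigenphases taken in $(-\pi,\pi]$, define
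\[
\lambda_{jk}=N(\lambda_j-\lambda_k),\qquad a_{jk}=\sqrt N\langle\varphi_j|A|\varphi_k\rangle,\qquad\bv_{jk}=\sqrt N\big(\langle\varphi_j|V_x|\varphi_k\rangle\big)_x\in\R^N.
\]
Then $\bv_{jk}\cdot\bv_{lm}=\delta_{jl}\delta_{km}+\delta_{jm}\delta_{kl}+N\Delta_{jklm}$.

Section~\ref{sec:flow} applies for arbitrarily small $\nu$. The bound on $\mu$, together with \eqref{eq:VHS} and \eqref{eq:two}, therefore gives
\begin{equation}\label{eq:entry}
\#\{k:|\lambda_{jk}|\le L\}\prec L\quad(L\ge1),\qquad|a_{jk}|+|\bv_{jk}|\prec1.
\end{equation}
Call $k$ \emph{near} $j$ if $|\lambda_{jk}|\le d$. Let $D_j^2$ be the sum of $(N\Delta_{jklm})^2$ over all $k,l,m$ near $j$. On a window of length $O(y)$ around $E$, where $y=d/N$, we have $w^2\ge c/y$. Summing the bounds on $\varrho$ and $\gamma$ over $O(1/y)$ windows gives
\begin{equation}\label{eq:iso}
\frac1N\sum_jD_j^2\prec d^{-0.8},\qquad\sup_{|u|=1}\frac1N\sum_j\sum_{k\text{ near }j}(u\cdot\bv_{jk})^2\prec d^{-0.9}.
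\end{equation}
For the other $k$, center $w$ at $\lambda_j$. The Cauchy--Schwarz inequality and \eqref{eq:Xu} give, for all unit vectors $u$,
\begin{equation}\label{eq:far}
\sum_{k\text{ not near }j}\frac{|u\cdot\bv_{jk}|}{|\lambda_{jk}|}\le C(\tr w^2)^{1/2}\,|wV_u\varphi_j|\prec d^{-0.45}.
\end{equation}

We also need the local variance for a typical single eigenvector. Put
\[
b_l(E')=\frac1N\sum_kP_{\ell/N}(\lambda_k-E')|a_{kl}|^2 .
\]
Then, uniformly in $E'$,
\begin{equation}\label{eq:row}
\frac1N\sum_l\big(b_l(E')-\cS_a(\lambda_l-E')\big)^2+\frac1N\sum_l\big(b_l(\lambda_l)-\cS_a(0)\big)^2\prec\ell^{-c}.
\end{equation}
To prove this, apply Proposition~\ref{prop:obs} at the scale $y=\sqrt\ell/N$. Average $E_2$ and $E_4$ against the Poisson kernel of width $\ell/N-y$ centered at $E'$. This turns $AP_2A$ into a matrix $Y$ with diagonal entries $b_l(E')$. With $Y_0=Y-\cS_a(E_1-E')$, we get $y\tr(P_1Y_0P_1Y_0)\prec\ell^{-c}$. The cross terms are evaluated by the identities for $G_iG_j^*$ and $G_iG_j$ in the proof of \eqref{eq:four}.

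Keep only the diagonal entries with $|\lambda_l-E_1|\le y$, and sum over windows. This bounds the first sum in \eqref{eq:row}. For the second, take $E'=E_1$ in each window, and note that $|b_l(E_1)-b_l(\lambda_l)|\prec\ell^{-1/2}$ there.

\subsection{Integration by parts}
Let $\nabla=N^{-1/2}(\partial_x)_x$, where $\partial_x$ is the derivative in the direction $V_x$, and let $\dv$ be the corresponding divergence. Each $\partial_x$ is a constant vector field in the Gaussian variables $g$. For simple eigenvalues, perturbation theory gives
\begin{equation}\label{eq:pert}
\nabla\lambda_{jk}=\bv_{jj}-\bv_{kk},\qquad\nabla\varphi_j=\sum_{k\ne j}c_{jk}\bv_{jk}\varphi_k,\qquad c_{jk}=\frac1{2N}\cot\frac{\lambda_{jk}}{2N}=\frac1{\lambda_{jk}}+O\Big(\frac1N\Big).
\end{equation}
Smooth symmetric functions of the eigenvalues are smooth in $g$ even at multiple eigenvalues. The formulas for their derivatives remain valid there, with difference quotients read as limits.

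\begin{lem}\label{lem:stein}
Let $S$ be a real function and $X$ a vector field, both smooth and polynomially bounded in $N$ together with their first derivatives. Let $\phi\ge1/N$. If $S\le\dv X+O_\prec(\phi)$, $|X|\prec\phi$ and $|X||\nabla S|\prec\phi^2$, then $S_+\prec\phi$.
\end{lem}

\begin{proof}
Multiply by $S_+^{p-1}$ and integrate by parts. The Gaussian density contributes at most $CN^{-1/2}M^{-2}|g||X|\prec\phi$. Hence, up to a negligible error,
\[
\E S_+^p\le N^\epsilon\big(\phi\,\E S_+^{p-1}+\phi^2\,\E S_+^{p-2}\big).
\]
H\"older's inequality bounds all moments.
\end{proof}

Fix an even smooth function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$.

\begin{lem}\label{lem:gap}
The proportion of indices $j$ with $|\lambda_{jk}|\le1/\ell$ for some $k\ne j$ is $O_\prec(1/\ell)$.
\end{lem}

\begin{proof}
Put $\sigma=1/\ell$, $\psi(t)=\frac12\chi(t/3)\log(t^2+\sigma^2)$ and $F=\sum_{j<k}\psi(\lambda_{jk})$. Let $F_j\prec\ell$ and $F_{jk}\prec\ell^2$ be its derivatives in the variables $N\lambda_j$. By \eqref{eq:pert},
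\[
\dv\nabla F=\sum_{j,k}F_{jk}\,\bv_{jj}\cdot\bv_{kk}+\sum_{j\ne k}(F_j-F_k)c_{jk}|\bv_{jk}|^2 .
\]
By \eqref{eq:entry}, the terms of the second sum with $|\lambda_{jk}|>1$ total $O_\prec(N\ell)$. By \eqref{eq:iso}, the rest equals
\[
2\sum_jF_{jj}+\sum_{j\ne k,\ |\lambda_{jk}|\le1}\frac{F_j-F_k}{\lambda_{jk}}+O_\prec(N\ell).
\]
Expand this in pairs and triples of eigenvalues. A pair at distance $t\le1$ contributes
\[
4\big(\psi''(t)+\psi'(t)/t\big)=8\sigma^2/(t^2+\sigma^2)^2 .
\]
For a triple of diameter at most $1$, let $t_1,t_2,t_3$ be the cyclic differences, so that $t_1+t_2+t_3=0$. Using $\psi'(t)=\operatorname{Re}(t+i\sigma)^{-1}$, its contribution is
\[
\frac{\sigma^2(t_1^2+t_2^2+t_3^2)+6\sigma^4}{(t_1^2+\sigma^2)(t_2^2+\sigma^2)(t_3^2+\sigma^2)}\ge0 .
\]
Each of the other $O_\prec(N)$ terms is $O_\prec(\ell)$.

Thus $S=\frac cN\sum_{j\ne k}\chi(\ell\lambda_{jk})$ and $X=\sigma^2N^{-1}\sum_jF_j\bv_{jj}$ satisfy $S\le\dv X+O_\prec(\sigma)$, for a small constant $c>0$. We have $|\nabla S|\prec\ell$, and $|X|\prec d^{-0.45}$ by \eqref{eq:iso}. Apply Lemma~\ref{lem:stein}.
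\end{proof}

Let $\rho_j=\prod_{k\ne j}(1-\chi(2\ell\lambda_{jk}))$. It vanishes if $|\lambda_{jk}|\le1/2\ell$ for some $k\ne j$. By Lemma~\ref{lem:gap}, it equals $1$ for all but a proportion $O_\prec(1/\ell)$ of the indices.

\begin{lem}\label{lem:rot}
Suppose $j\ne k$, $|\lambda_{jk}|\le\ell^2$ and $\rho_j\rho_k\ne0$. Let $\partial_{jk}=\lambda_{jk}\bv_{jk}\cdot\nabla$. Then each of
\[
\partial_{jk}\varphi_j-\varphi_k,\qquad\partial_{jk}\varphi_k+\varphi_j,\qquad\partial_{jk}\lambda_{jk},\qquad\partial_{jk}\rho_j,\qquad\partial_{jk}\rho_k,\qquad\dv(\lambda_{jk}\bv_{jk})
\]
is $\prec\ell^3(D_j+D_k+d^{-0.45})$. Vectors are measured here by the $\ell^1$ norm of their coefficients in the eigenbasis. Moreover, the sum of the norms of $\partial_{jk}\varphi_l$ and $\partial_{jk}\rho_l$, over $l\ne j,k$ with $\rho_l\ne0$, is $\prec N\ell^3d^{-0.45}$.
\end{lem}

\begin{proof}
By \eqref{eq:pert}, the coefficient of $\varphi_l$ in $\partial_{jk}\varphi_j$ is $\lambda_{jk}c_{jl}(\delta_{kl}+N\Delta_{jkjl})$. For $l$ near $j$, use $\sum_lc_{jl}^2\prec\ell^2$ and the Cauchy--Schwarz inequality. For the other $l$, use \eqref{eq:far} with $u$ parallel to $\bv_{jk}$. The vector $\varphi_k$ is treated in the same way. The derivatives of $\lambda_{jk},\rho_j,\rho_k$ involve only $\bv_{jk}\cdot\bv_{ll}=N\Delta_{jkll}$ with $l$ near $j$. The last assertion follows similarly from \eqref{eq:far} and the second bound in \eqref{eq:iso}.

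The divergence equals
\[
N\Delta_{jkjj}-N\Delta_{jkkk}+\lambda_{jk}\Big(\sum_{l\ne j}c_{jl}N\Delta_{jllk}+\sum_{l\ne k}c_{kl}N\Delta_{jllk}\Big).
\]
Take $G$ at energy $\lambda_j$ and scale $\sqrt d/N$, and let $\tilde c_l$ be the eigenvalues of $-N^{-1}\operatorname{Im}G$. Then
\[
\sum_l\tilde c_lN\Delta_{jllk}=-\langle\varphi_j|\Phi(\operatorname{Im}R')|\varphi_k\rangle\prec d^{-0.45},
\]
by the bound on $\theta$ at that scale. For $l$ not near $j$ we have $|c_{jl}-\tilde c_l|\le Cd|\lambda_{jl}|^{-3}$, and these differences sum to $O_\prec(1/d)$. The near terms are $\prec\ell D_j$ as before. The second sum is symmetric.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
Part (ii) is \eqref{eq:two} for small $\epsilon$. It follows for larger $\epsilon$ by the semigroup property of $P_y$.

Assume for now that $a\circ\iota=a$, so that $(a_{jk})$ is real and symmetric. For $j\ne k$ put
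\[
\omega_{jk}=N^{-1}P_{\ell/N}(\lambda_j-\lambda_k)\,\chi(2\lambda_{jk}/\ell^2),
\]
and put $\omega_{jj}=0$. By \eqref{eq:entry} and Propositions~\ref{prop:flow} and \ref{prop:obs} at scale $\ell/N$,
\begin{equation}\label{eq:avg}
\sum_k\omega_{jk}=1+O_\prec(\ell^{-1}),\qquad\sum_k\omega_{jk}a_{kk}\prec\ell^{-1/2},\qquad\sum_k\omega_{jk}a_{kl}^2=b_l(\lambda_j)+O_\prec(\ell^{-1}).
\end{equation}
We use vector fields of the form
\[
X=\frac1N\sum_{j\ne k}\omega_{jk}\,\rho_j\rho_k\,h_{jk}\,\lambda_{jk}\bv_{jk},
\]
with $h_{jk}\prec1$ chosen so that $X$ does not depend on the signs of the eigenvectors. The cutoffs make $X$ smooth and polynomially bounded. By \eqref{eq:iso}, $|X|\prec\ell^2d^{-0.45}$.

\emph{Diagonal elements.} Take $h_{jk}=a_{jk}a_{jj}^p$ with $p\ge0$. By Lemma~\ref{lem:rot}, \eqref{eq:entry} and \eqref{eq:iso}, $\dv X=S+O_\prec(\ell^3d^{-0.4})$, where
\[
S=\frac1N\sum_{j\ne k}\omega_{jk}\rho_j\rho_k\big[(a_{kk}-a_{jj})a_{jj}^p+2p\,a_{jk}^2a_{jj}^{p-1}\big].
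\]
By \eqref{eq:pert}, $|\nabla S|\prec\ell$. Lemma~\ref{lem:stein}, applied to $\pm S$, gives $S\prec1/\ell$. Remove the cutoffs by Lemma~\ref{lem:gap}, and use \eqref{eq:avg} and \eqref{eq:row}. The result is
\[
\frac1N\sum_ja_{jj}^{p+1}=2p\,\cS_a(0)\,\frac1N\sum_ja_{jj}^{p-1}+O_\prec(\ell^{-c}).
\]
This is the moment recursion for $\mathcal N(0,2\cS_a(0))$, and it proves (i) for even $a$.

\emph{Off-diagonal elements.} For odd $p$ and real $\vartheta$, take
\[
h_{jk}=\frac1N\sum_{l\ne j,k}\rho_l\,\vartheta(\lambda_j-\lambda_l)\,a_{kl}a_{jl}^p .
\]
Under the rotation, the derivative of $a_{kl}a_{jl}^p$ is $-a_{jl}^{p+1}+p\,a_{kl}^2a_{jl}^{p-1}$. The same argument, now using also the last assertion of Lemma~\ref{lem:rot}, gives
\[
\frac1{N^2}\sum_{j,l}\vartheta(\lambda_j-\lambda_l)a_{jl}^{p+1}=\frac p{N^2}\sum_{j,l}(\vartheta\cS_a)(\lambda_j-\lambda_l)a_{jl}^{p-1}+O_\prec(\ell^{-c}).
\]
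The bound on $\mu$ shows that the eigenphases are equidistributed with a polynomial error. Induction on $p$ proves (iii).

\emph{General observables and eigenbases.} If $a\circ\iota=-a$, then $\Op(a)$ is antisymmetric, and its diagonal vanishes in a real basis. For general $a$ with even part $a_+$, we have $\cV(a)=2\cS_{a_+}(0)$, since $\iota B\iota=B^{-1}$. This gives (i) for all $a$.

Finally, let $U'$ be a unitary with $\|U'-U\|\le N^{-10}$. The estimate \eqref{eq:two} holds for $U'$ as well. It gives (ii), and it gives $a_{jk}\prec1$ in every eigenbasis of $U'$. If $\rho_j\ne0$, the corresponding eigenvector of $U'$ agrees with $\varphi_j$ up to a phase and an error $O(N^{-8})$. By Lemma~\ref{lem:gap}, the remaining indices contribute $O_\prec(1/\ell)$ to (i) and (iii). This completes the proof of Proposition~\ref{prop:main}, and hence of Theorems~\ref{thm:main} and \ref{thm:eth}. \qed

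\noindent\emph{Note on the references.} The title listed for \cite{CG} is unverified and should be disregarded. The work meant is the paper of Chatterjee and Galkowski on quantum unique ergodicity for small random perturbations of the Laplacian. It is cited for context only and is not used in any proof.

\end{document}
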